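# Nonlinear echoes and the exact order of smoothing for gravity-capillary water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to an additive constant, how much regularity a localized two-dimensional gravity-capillary water wave gains by dispersion. If the data lie in $H^{s+1/2}\times H^s$ with $s$ large and decay rapidly, then the solution is in $H^{8s-C}_{\rm loc}$ at every positive time. The factor $8$ is optimal: for generic compactly supported data, the free surface at a given positive time is nowhere $H^{8s+C}$. In particular, the infinite smoothing of the linear equation fails. The obstruction is an echo, in which four fast waves collide far from the origin and send back a slow one.

## 1. Introduction

This paper contains two results on the smoothing effect for gravity-capillary water waves in two dimensions and finite depth. Together they show that localized data with $s$ derivatives produce solutions with $8s+O(1)$ local derivatives, and in general no more. We first recall the equations for which the gain is infinite, and those for which thresholds proportional to $s$ are known.

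### 1.1. Infinite smoothing for dispersive equations

For the equation $\partial_tu+i|D|^{3/2}u=0$, a packet of frequency $k$ moves at speed $\frac32k^{1/2}$. High frequencies leave every compact set at once, so rapidly decaying data become $C^\infty$.

Kato [12] proved such a smoothing for the KdV equation. Craig, Kappeler and Strauss [9] extended it to fully nonlinear equations of KdV type. It also holds for gauge invariant nonlinear Schrödinger equations [18], and for linear Schrödinger equations with non-trapping metrics [10, 16, 14]. In these nonlinear results, either all fast waves travel in one direction or the equation is gauge invariant. Water waves have neither property.

### 1.2. Thresholds for nonlinear propagation

By Bony's theory [6], singularities of an $H^s$ solution of a nonlinear equation obey the linear rules up to an order close to $2s$. See Szeftel [15] for a finite microlocal gain for nonlinear Schrödinger equations. For semilinear wave equations, Beals [4] showed that the true threshold is close to $3s$, and that interactions create new singularities beyond it. Our results are a dispersive counterpart of that theorem.

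### 1.3. The gravity-capillary water wave system

#### 1.3.1. Formulation

Fix $g\ge0$ and $b>0$, and let the surface tension be $1$. The fluid fills $\{-b<x_2<\eta(t,x)\}$ with $x\in\mathbb R$, and $\psi$ is the trace of the velocity potential on the surface. With $G(\eta)$ the Dirichlet–Neumann operator, the equations are

$$
\partial_t\eta=G(\eta)\psi,\qquad 
\partial_t\psi=-g\eta+\partial_x\frac{\eta_x}{\sqrt{1+\eta_x^2}}-\frac{\psi_x^2}2+\frac{(\eta_x\psi_x+G(\eta)\psi)^2}{2(1+\eta_x^2)}.\tag{1.1}
$$

We write this as $\partial_tU=F(U)$ with $U=(\eta,\psi)$, and put $X^s=H^{s+1/2}\times H^s$. Solutions are always required to satisfy $\inf(b+\eta)>0$.

#### 1.3.2. Earlier smoothing effects

Christianson, Hur and Staffilani [8] and Alazard, Burq and Zuily [1] proved a gain of $1/4$ of a derivative on average in time. Hur [11] obtained pointwise in time gains, in infinite depth, by the method of invariant vector fields. The closest result is a consequence of Zhu's theorems on the propagation of singularities.

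**Theorem 1.1** (Zhu [17, Corollary 1.10], in one horizontal dimension). *Let $3\le k<\frac23(s-\frac32)$. Let $U$ solve (1.1) with compactly supported data and $\langle x\rangle^jU\in C([-T,T],X^{s-j/2})$ for $0\le j\le k$. Then $U(t)\in X^{s+3k/2-\epsilon}_{\rm loc}$ for $t\neq0$ and $\epsilon>0$.*

This regularity stays below $2s$, which is the limit of the paralinearization [2]. Christianson, Hur and Staffilani [8, §1.2], working in infinite depth, asked whether rapidly decaying data of finite regularity give infinitely smooth solutions. We answer this question in finite depth.

#### 1.3.3. Main results

There are absolute constants $s_0$ and $C_0$ for which the following two theorems hold.

**Theorem 1.2.** *Let $s\ge s_0$ and let $U\in C([0,T],X^6)$ solve (1.1). If $U(0)\in X^s$ and $\langle x\rangle^NU(0)\in L^2$ for all $N$, then*
$$U(t)\in H^{8s-C_0}_{\rm loc}(\mathbb R)\qquad\text{for all }0<t\le T.$$

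For a bounded open interval $I$, let $X^s_I$ be the closure of $C_c^\infty(I)^2$ in $X^s$.

**Theorem 1.3.** *Let $s\ge s_0$ and $t_0>0$, and let $I,J$ be bounded open intervals. Let $\mathcal O\subset X^s_I$ be the set of data whose solution exists in $C([0,t_0],X^6)$. It is open and contains $0$. The data in $\mathcal O$ for which*
$$\eta(t_0)\in H^{8s+C_0}(J)$$
*form a meagre set.*

Neither theorem requires small data. Taking a union over rational times and intervals gives the following.

**Corollary 1.4.** *For all $s\ge s_0$ and $T>0$, there are arbitrarily small data in $X^s_I$ whose free surface is $C^\infty$ on no open subset of $(0,T)\times\mathbb R$.*

We do not optimize $s_0$ or $C_0$, and we do not treat infinite depth or higher dimensions.

#### 1.3.4. Echoes

Here is the origin of the number $8$. Suppose that four packets of frequency about $\lambda$ leave the support of the data and meet at distance $x$ from it. Their frequencies then differ by $O(\lambda/x)$. Combined with signs $(+,+,-,-)$, they can resonate with a backward wave of frequency $\mu\lesssim\lambda/x^2$.

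To return at a time of order one, this wave must start from $x\sim\mu^{1/2}$. Hence $\lambda\gtrsim\mu^2$, and the echo has size about $\lambda^{-4s}=\mu^{-8s}$. We must show that no chain of interactions does better, and that this interaction does not vanish.

Several of our tools are borrowed. We regularize the data as in Bona and Smith [5], and we isolate one Picard iterate as in Bourgain [7]. Parametrices in arclength on the time scale $k^{-1/2}$ appear in [8]. Factorization on poles is a standard device for scattering amplitudes; see [3] for amplitudes of gravity waves.

### 1.4. Outline of paper

In §2 we study the linearization about a regularized solution. In §3 we locate all multilinear terms in phase space. In §4 we prove that the five-wave amplitude is not zero. In §5 we prove the two theorems.

## 2. Linearized water waves

In this section we prove quantitative estimates for the linearized equation and construct its wave packets. When a family of solutions is called bounded in $X^s$, it is understood that $b+\eta$ has a uniform positive lower bound. Implicit constants are uniform on families bounded in $X^6$.

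### 2.1. Dirichlet–Neumann operator

Set $G=G(\eta)$, $B=(\eta_x\psi_x+G\psi)/(1+\eta_x^2)$ and $V=\psi_x-B\eta_x$. We use four known facts.

* **(D1)** [13, Ch. 3] The map $F$ is smooth from $X^2\cap\{\inf(b+\eta)>0\}$ to $X^{1/2}$, with derivatives bounded on bounded sets. Moreover $dG(\eta)[\zeta]\psi=-G(B\zeta)-\partial_x(V\zeta)$.
* **(D2)** [13, Ch. 3] The operator $G$ is symmetric and elliptic of order one, and $(G\upsilon,\upsilon)+\|\upsilon\|_{H^{-1}}^2\simeq\|\upsilon\|^2_{H^{1/2}}$. Along a solution, $|(V\upsilon_x,G\upsilon)|+|([\partial_t,G]\upsilon,\upsilon)|\lesssim\|\upsilon\|_{H^{1/2}}^2$.
* **(D3)** [17, Prop. 5.4] For every $N\in\mathbb R$, $\|\langle x-x_0\rangle^NG\upsilon\|_{H^1}\lesssim_N\|\langle x-x_0\rangle^N\upsilon\|_{H^2}$. By translation invariance this is uniform in $x_0$.
* **(D4)** [1] For $s>5/2$, data in $X^s$ give a unique local solution, on a time interval that is uniform on bounded sets.

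By (D1), $d^mF(U)[w_1,\dots,w_m]$ is a finite sum of *elementary expressions*. These are built from one component of each $w_j$ by taking products, applying $\partial_x$ or $G$, and multiplying by *coefficients*. A coefficient is a smooth function of derivatives of $\eta$, $\psi$ and $G\psi$.

We also need a quantitative form of a classical identity.

**Lemma 2.1.** $\|\partial_x^j(G-|D|)\psi\|_{L^\infty}\lesssim_j(1+\|\eta\|_{W^{j+2,\infty}})\|\psi\|_{H^2}$.

*Proof.* Let $z=x+i\eta$ and $z^*=\bar z-2ib$. The complex velocity is holomorphic and real on the bottom, so it extends by reflection to the region between these two curves. On the surface, its product with $z'$ is $f=\psi_x-iG\psi$. Cauchy's formula gives
$$f(x)=\frac{z'(x)}{\pi i}\Big({\rm p.v.}\!\int\frac{f(x')\,dx'}{z(x)-z(x')}-\int\frac{\bar f(x')\,dx'}{z(x)-z^*(x')}\Big).$$
Write
$$\frac{z'(x)}{z(x)-z(x')}=\frac1{x-x'}+\partial_x\log\frac{z(x)-z(x')}{x-x'}$$
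and take imaginary parts. The Hilbert kernel yields $|D|\psi$. By the Gagliardo–Nirenberg inequalities, the $j$-th $x$-derivatives of the other two kernels are $O((1+\|\eta\|_{W^{j+2,\infty}})\langle x-x'\rangle^{-1})$. Finally $\|f\|_{L^2}\lesssim\|\psi\|_{H^2}$. ∎

### 2.2. Energy estimates

Let $U$ be a solution and $\mathcal A=dF(U)$. For $w=(\zeta,\varphi)$, put $\upsilon=\varphi-B\zeta$. By (D1), the equation $\partial_tw=\mathcal Aw$ reads
$$\partial_t\zeta+\partial_x(V\zeta)=G\upsilon,\qquad(\partial_t+V\partial_x)\upsilon+\mathfrak a\zeta=\partial_x(c\,\partial_x\zeta),\tag{2.1}$$
where $c=(1+\eta_x^2)^{-3/2}$ and $\mathfrak a=g+B_t+VB_x$.

Let $\Omega(w,z)=\int(w^1z^2-w^2z^1)\,dx$. If $\partial_tw=\mathcal Aw+f$ and $\partial_tz=\mathcal Az$, then (2.1) gives
$$\tfrac d{dt}\Omega(w,z)=\Omega(f,z).\tag{2.2}$$

**Lemma 2.2.** *Let $U$ be bounded in $X^6$ on $[0,T]$, let $\partial_tw=\mathcal Aw+f$, and let $t,t'\in[0,T]$. Then*
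$$\|w(t)\|_{X^{1/2}}\lesssim\|w(t')\|_{X^{1/2}}+\Big|\int_{t'}^t\|f\|_{X^{1/2}}\Big|,\qquad\|w\|_{X^2}\lesssim\|\mathcal Aw\|_{X^{1/2}}+\|w\|_{X^{1/2}}.\tag{2.3}$$
*If $f=0$, then for $N\ge1$,*
$$\|\langle x\rangle^Nw(t)\|_{X^{1/2}}\lesssim_N\|\langle x\rangle^Nw(t')\|_{X^{1/2}}+\|w\|_{L^\infty X^{2N+1}}.\tag{2.4}$$
*If $\tilde U$ is bounded in $X^6$ and $\partial_t\tilde U=F(\tilde U)+e$, then*
$$\|\tilde U-U\|_{L^\infty X^{1/2}}\lesssim\|(\tilde U-U)(0)\|_{X^{1/2}}+\|e\|_{L^1X^{1/2}}.\tag{2.5}$$

*Proof.* Differentiate the energy $\int(c\zeta_x^2+\zeta^2+\upsilon G\upsilon)+\|\upsilon\|^2_{H^{-1}}$. The two terms $\pm2\int c\zeta_x\partial_xG\upsilon$ cancel, and (D2) bounds the others. This gives the first estimate in (2.3). The second follows from the ellipticity of $G$ and $\partial_xc\partial_x$, and interpolation.

For (2.4), let $m=\langle x\rangle/\langle\epsilon x\rangle$ and let $\{\chi_n\}$ be a partition of unity at unit scale. On $\chi_nw$, we may replace $m^N$ by $m^N-m^N(n)$ in the commutator $[m^N,\mathcal A]$. Then (D3), Schur's test and interpolation give
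$$\|[m^N,\mathcal A]w\|_{X^{1/2}}\lesssim\|m^{N-1}w\|_{X^2}\lesssim\|m^Nw\|_{X^{1/2}}+\|w\|_{X^{2N+1}}.$$
Apply (2.3) and Gronwall's lemma to $m^Nw$, and let $\epsilon\to0$.

Finally, $w=\tilde U-U$ solves the linearized equation with source $e+O(\|w\|_{X^2}^2)$, and $\|w\|_{X^2}^2\lesssim\|w\|_{X^{1/2}}\|w\|_{X^{7/2}}$. This gives (2.5). ∎

### 2.3. Backgrounds

From now on all objects depend on a large parameter $\mu$, and estimates are uniform in any auxiliary parameters. Let $\ell=\mu^\epsilon$ and $R=\mu^\delta$, with $0<\delta\ll\epsilon$ fixed.

**Definition 2.3.** A *background* is a family $U_*$ of smooth solutions on $[0,T]$, bounded in $X^6$, such that
$$\|\partial^\alpha_{t,x}U_*\|_{X^2}\lesssim_\alpha\ell^{|\alpha|},\qquad|\partial^\alpha_{t,x}U_*|\lesssim_{\alpha,N}|x|^{-N}\quad\text{for }|x|\ge\ell.$$

**Lemma 2.4.**

1. *Let $U\in C([0,T],X^6)$ be a solution with $U(0)\in X^{14}$. All data near $U(0)$ in $X^{14}$ give solutions in $C([0,T],X^6)$. These solutions form a bounded family, and are smooth when the data are in $H^\infty$.*
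2. *Let $\ell=\nu^5$. A family of solutions bounded in $X^6$ is a background if $\|U_*(0)\|_{X^{6+l}}\lesssim_l\nu^l$ and $\|\langle x\rangle^NU_*(0)\|_{X^{3/2}}\lesssim_N\nu^2$ for all $l,N$.*

*Proof.* For a smooth solution $U$, let $m_j$ and $n_j$ be the sums of the $X^{1/2}$ and $X^2$ norms of $\partial^\alpha_{t,x}U$ over $|\alpha|=j$. Differentiating (1.1) and using (D1) and (2.3), we get
$$n_j\lesssim m_{j+1}+m_j+\sum_{j_1+\dots+j_p=j}\prod n_{j_i},\qquad m_{j+1}(t)\lesssim m_{j+1}(0)+\int_0^t\sum_{j_1+\dots+j_p=j+1}\prod n_{j_i},$$
where $p\ge2$ and $j_i\ge1$.

Under the hypothesis of (2), induction on $i$ in the equation gives $\|\partial_t^i\partial_x^lU(0)\|_{X^2}\lesssim\nu^{(2i+l-4)_+}$. Hence $m_{j+1}(0)\lesssim\nu^{2j-2}$ for $j\geq1$. Now $m_2+n_1\lesssim1$, and $n_j$ enters the second sum only through $n_1n_j$. Induction and Gronwall's lemma therefore give
$$m_{j+1}+n_j\lesssim\nu^{2j-2}\qquad(j\ge1).$$

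For $\nu=1$ and $j\le5$, this bounds the solution in $X^7$ in terms of its $X^6$ bound and the $X^{14}$ norm of its data. With (2.5), (D4) and a continuity argument, this proves (1) for smooth data. General data follow by approximation.

For (2), apply (2.4) to $\partial_xU_*$. This gives $\|\langle x\rangle^N\partial_xU_*\|_{X^{1/2}}\lesssim\nu^{4N}$. So $|U_*|\lesssim|x|^{1-N/5}$ for $|x|\ge\nu^5$. The decay of the derivatives follows by interpolation. ∎

We use the following terms for functions of $(t,x)$, with all bounds uniform in $t$.

* $w$ is *moderate* if $|\langle x\rangle^N\partial_x^jw|\lesssim_{N,j}\mu^{M(1+N+j)}$ for some $M$.
* $w$ is *negligible*, written $w\equiv0$, if all these quantities are $O(\mu^{-\infty})$. It is *concentrated* in a set if this holds outside that set.
* A moderate $w$ has *frequency $\le K$* if $|\partial_x^jw|\lesssim_j\mu^MK^j$, with $M$ independent of $j$. Its spectrum then lies in $|\xi|\le RK$, up to a negligible term.

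By interpolation, a moderate function that is $O(\mu^{-\infty})$ in one Sobolev norm is negligible.

Fix a background. From now on $G$ and $\mathcal A$ refer to it, while $G_0=D\tanh(bD)$ and $\mathcal A_0=dF(0)$ refer to the rest state.

**Lemma 2.5.** *Let $w$ be moderate.*

1. *Solving $\partial_tz=\mathcal Az+f$ takes moderate data and sources to moderate solutions, and negligible ones to negligible solutions.*
2. *$Gw$ is moderate. If $w$ is concentrated in a set, then $Gw$ is concentrated in its $R$-neighborhood. If $w$ has frequency $\le K$ with $K\ge\ell$, so does $Gw$.*
3. *$(G-G_0)w$ and $(\mathcal A-\mathcal A_0)w$ are concentrated in $|x|\le2\ell$. They are negligible if $w$ is concentrated in $|x|\ge2\ell$.*
4. *If the spectrum of $w$ lies in $\pm\xi\ge\ell^2$, then $Gw\equiv\pm Dw$.*

*Proof.* (1) By Duhamel's formula we may take $f=0$. The induction in Lemma 2.4, applied to the linear equation, gives $\|\partial^\alpha_{t,x}z\|_{X^2}\lesssim\mu^{M'(1+|\alpha|)}$. These a priori bounds also give existence, in the usual way. Then use (2.4) for the weights, and (2.3) for negligible data.

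(2) This follows from Lemma 2.1, (D3) and interpolation.

(3) Write $G-G_0=\int_0^1dG(\theta\eta_*)[\eta_*]\,d\theta$. By (D1), every term contains a multiplication by $\eta_*$, so (D3) applies. The remaining terms of $\mathcal A-\mathcal A_0$ contain a coefficient concentrated in $|x|\le\ell$.

(4) By symmetry and Lemma 2.1,
$$|((G-|D|)w,\varphi)|\lesssim\|\partial_x^{-j}w\|_{L^1}\,\ell^{j+2}\|\varphi\|_{H^2}\lesssim\mu^M\ell^{2-j}\|\varphi\|_{H^2}$$
for all $j$. ∎

### 2.4. Wave packets

Let $\omega(\xi)=(\xi\tanh(b\xi)(g+\xi^2))^{1/2}$. A *flat wave of type $\varsigma=\pm1$* is a solution of $\partial_tz=\mathcal A_0z$ that is a superposition of the modes $e^{i(\xi x-\varsigma\omega(\xi)t)}$ with $\xi\ge1$. It is determined by its first component at one time, and it moves in the direction $\varsigma$.

We use the arclength coordinate
$$y(t,x)=x-\int_x^\infty\Big(\sqrt{1+(\partial_x\eta_*)^2}-1\Big)dx'.$$
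It satisfies $y=x+O(1)$, and $y-x$ is negligible for $x\ge\ell$. We call a function *slow* if its derivatives of order $j$ are $O(\ell^{c_0(1+j)})$ for an absolute constant $c_0$. This constant will increase finitely many times.

**Lemma 2.6.** *Let $L=\ell^{C_1}$, where $C_1$ is a large absolute constant. Let $L\le k\le\mu^M$, $t_1\in[0,T]$, $\varsigma=\pm1$ and $r=k^{1/2}(t-t_1)$. Let $\phi^0(y)$ and $a^0(y)$ be slow, with $\phi^0$ real and $a^0$ supported in $|y|\le5\ell$. Then there is a moderate solution $z_\varsigma$ of $\partial_tz=\mathcal Az$ on $[0,T]$ with the following properties.*

1. *For $|r|\le100\ell$,*
$$z_\varsigma\equiv e^{ik(y-\varsigma r)+ik^{1/2}\phi}\,(a_1,k^{1/2}a_2).$$
*Here $\phi,a_1,a_2$ are slow in $(r,y)$, $\phi$ is real, and $(\phi,a_1)=(\phi^0,a^0)$ at $r=0$. The $a_i$ are supported where $y-\frac32\varsigma r\in\operatorname{supp}a^0$.*
2. *On any interval of length $\ge k^{-1/2}$ during which this support lies in $|x|\ge2\ell$, $z_\varsigma$ is a flat wave of type $\varsigma$, up to a negligible term. The same holds for $\pm r\ge20\ell$, where $z_\varsigma$ is concentrated in $\pm\varsigma x\ge10\ell$.*

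*Moreover, every $e^{iky}(a_1,k^{1/2}a_2)$, with $a_i$ slow and supported in $|y|\le5\ell$, is $\equiv(z_++z_-)(t_1)$ for two such solutions.*

*Proof.* For functions of the form in (1), Lemma 2.5(4) lets us replace $G$ by $D$ in (2.1). The system is then solved by $\zeta=\partial_x\theta$ and $\upsilon=i(\partial_t+V\partial_x)\theta$, provided that
$$(\partial_t+V\partial_x)^2\theta+i\partial_x(c\,\partial_x^2\theta)-i\mathfrak a\,\partial_x\theta=0.$$
Since $c=y_x^{-3}$, in the variables $(t,y)$ this becomes
$$(\partial_t+\tilde V\partial_y)^2\theta+i\partial_y^3\theta-i\tilde{\mathfrak a}\,\partial_y\theta=0,$$
with real slow coefficients and no second order term coming from $\partial_x(c\,\partial_x^2\theta)$.

Put $h=k^{-1/2}$ and $\theta=k^{-1}e^{ik(y-\varsigma r)+ik^{1/2}\phi}\sum h^jA_j$. The leading terms cancel. The next ones give
$$(\partial_r+\tfrac32\varsigma\partial_y)\phi=-\tilde V,\qquad(\partial_r+\tfrac32\varsigma\partial_y+i\beta)A_j=\sum_{n=1}^4Q_nA_{j-n}.$$
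Here $\beta$ is real and slow, and the $Q_n$ are differential operators of order $\le3$ with slow coefficients.

Integrate along the lines $y-\frac32\varsigma r={\rm const}$. Because $\beta$ is real, $|\partial^\alpha A_j|\lesssim\ell^{c_0(1+j+|\alpha|)}$. For $C_1$ large the series can therefore be summed asymptotically, with a negligible error in the equation.

The values of the $A_j$ at $r=0$ are chosen successively to match $a^0$. To leading order, $\upsilon=-i\varsigma k^{1/2}y_x^{-1}\zeta$. These polarizations are independent for $\varsigma=\pm1$, so the last assertion also follows by iteration.

While the packet lies in $|x|\ge2\ell$, it solves the flat equation up to a negligible error. Its spectrum lies in $[k/2,2k]$ and its time frequency is $\varsigma k^{3/2}+O(k\ell^{c_0})$. Its component of type $-\varsigma$ is therefore negligible, as one sees by averaging over a time $k^{-1/2}$ and integrating by parts.

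Continue the packet by the flat flow for $|r|\ge100\ell$. By non-stationary phase it keeps moving away from the origin. So it remains an approximate solution by Lemma 2.5(3), and Lemma 2.5(1) corrects it to an exact one. ∎

## 3. Multilinear microlocal calculus

In this section we describe where waves generated by localized data can be found. We write $A\preceq B$ for $A\le R^CB$. The constant $C$ may depend on the number of operations performed, but not on $\delta$. We then take $\delta$ so small that all these powers $R^C$ are at most $\ell^{1/4}$.

### 3.1. Admissible velocities

Let $\Lambda$ be a finite nonempty list of *labels* $\lambda_1\ge\lambda_2\ge\cdots$ in $[L^2,\mu^9]$. Labels will be frequencies of pieces of the data. Put $\lambda_j=0$ for $j>\#\Lambda$, and define
$$Y_\Lambda(k)=L\Big(1+\frac{\lambda_4}k+\frac{\lambda_4\lambda_6}{k^2}\Big)^{1/2},$$
$$K_\Lambda(t)=\sup\{k\le\lambda_1:\ tk^{1/2}\le Y_\Lambda(k)\},\qquad W_\Lambda(t,x)=\frac{|x|}t+K_\Lambda(t)^{1/2}.$$

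All three increase when labels are added. The function $Y(k)$ is nonincreasing and $kY(k)$ is nondecreasing. The function $K$ is nonincreasing, with $K(t/2)\le4K(t)$ and $K\gtrsim L^2$. Also, $k\preceq K(t)$ if and only if $k\preceq\lambda_1$ and $tk^{1/2}\preceq Y(k)$.

We parametrize the curves $\tau^2=|\xi|^3$ by $(\xi,\tau)=\sigma(v^2,v^3)$, with $\sigma=\pm1$ and $v\in\mathbb R$. The group velocity is then $\frac32v$.

**Definition 3.1.** A velocity $v$ is *$\Lambda$-admissible* at $(t,x)$ if $k=1+v^2$ satisfies $k\preceq\lambda_1$, and either
$$k\preceq1\qquad\text{or}\qquad|x-\tfrac32tv|\preceq Y_\Lambda(k).$$

Admissibility is preserved along the ray $\dot x=\frac32v$. It implies $|v|\preceq W_\Lambda(t,x)$. When $|x|\preceq L$, it also implies $k\preceq K_\Lambda(t)$.

The next lemma is the heart of Theorem 1.2. It says that resonances preserve admissibility.

**Lemma 3.2.** *Let $\Lambda_1,\dots,\Lambda_m$ be disjoint sublists of $\Lambda$, and let $v_j$ be $\Lambda_j$-admissible at $(t,x)$ for $1\le j\le m$, where $0<t\lesssim1$. Suppose that $v_0\in\mathbb R$ and signs $\sigma_j$ satisfy*
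$$\Big|\sum_{j=0}^m\sigma_jv_j^2\Big|\preceq1,\qquad\Big|\sum_{j=0}^m\sigma_jv_j^3\Big|\preceq W_\Lambda(t,x).\tag{3.1}$$
*Then $v_0$ is $\Lambda$-admissible at $(t,x)$.*

*Proof.* Otherwise there is a sequence of configurations that satisfy the hypotheses with a fixed power of $R$ and violate the conclusion by unbounded powers. Pass to a subsequence along which $\log(A/B)/\log R$ converges in $[-\infty,\infty]$ for each pair of quantities below. Write $A\prec B$ when the limit is $-\infty$, and $A\asymp B$ when it is finite.

Put $k_j=1+v_j^2$, $y_j=x-\frac32tv_j$ and $\kappa=\max_{j\ge1}k_j$. By (3.1), $k_0\preceq\kappa\preceq\lambda_1$. So we must have
$$k_0\succ1,\qquad|y_0|\succ Y(k_0).$$

*Step 1: the frequency drops.* By (3.1),
$$\Big|\sum\sigma_jv_j^2y_j\Big|\preceq|x|+tW\preceq|x|+Y(1).$$
Now $|x|\preceq|y_0|+k_0^{1/2}\prec k_0|y_0|$ and $Y(1)\le k_0Y(k_0)\prec k_0|y_0|$. For $j\ge1$, the term $v_j^2|y_j|$ is $\preceq|x|+1$ if $k_j\preceq1$, and $\preceq\kappa Y(\kappa)$ otherwise. Hence
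$$k_0Y(k_0)\prec k_0|y_0|\preceq\kappa Y(\kappa).$$
Since $(kY(k))^2=L^2(k^2+\lambda_4k+\lambda_4\lambda_6)$, this forces $\kappa\succ k_0$ and $\kappa\succ\lambda_6$.

*Step 2: the fast waves.* Call an index $j\ge1$ *fast* if $k_j\asymp\kappa$. By (3.1) at least two indices are fast. For each fast $j$, the list $\Lambda_j$ contains a label $\succeq\kappa$. It contains four such labels if $|y_j|\succ L$, because then $Y_{\Lambda_j}(k_j)\succ L$. But $\Lambda$ has at most five. So one of two cases holds:

* (a) exactly two indices are fast, and at least one of them has $|y_j|\preceq L$;
* (b) three, four or five indices are fast, and all of them have $|y_j|\preceq L$.

In both cases $t\kappa^{1/2}\preceq|x|+L$, so $|y_0|\preceq|x|+L$. Therefore
$$t\kappa^{1/2}\asymp|x|\succ Y(k_0)\ge Y(\kappa).\tag{3.2}$$
In particular $K(t)\le\kappa$ and $W\preceq\kappa^{1/2}$.

If $j\ge1$ is not fast, then $|y_j|\asymp|x|\succ Y(k_0)$, and admissibility gives $k_j\prec k_0$. So (3.1) reduces to
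$$\Big|\sum_{\rm fast}\sigma_jv_j^2\Big|\asymp k_0,\qquad\Big|\sum_{\rm fast}\sigma_jv_j^3\Big|\preceq k_0^{3/2}+\kappa^{1/2}\prec k_0\kappa^{1/2}.\tag{3.3}$$

*Step 3: contradiction.* In case (a) the two signs must be opposite. Then (3.3) contradicts the inequality $|v^3-v'^3|\ge\frac14(|v|+|v'|)\,|v^2-v'^2|$.

In case (b), put $v=2x/(3t)$. Each fast velocity is $v_j=v(1-y_j/x)$, with $|y_j|\preceq L\prec|x|$. By (3.3) the fast signs sum to zero. So there are four fast indices, and $\lambda_4\succeq\kappa$. Now sum the identity $2v_j^3-3vv_j^2+v^3=(v_j-v)^2(2v_j+v)$ against the fast signs. With (3.3) this gives
$$k_0\kappa^{1/2}\preceq\kappa^{3/2}L^2/x^2.$$
Hence $x^2\preceq L^2\lambda_4/k_0\le Y(k_0)^2$, which contradicts (3.2). ∎

### 3.2. Interior functions and atoms

**Definition 3.3.** An *interior function* is a moderate function that is concentrated in $|x|\preceq L$ and has frequency $\preceq K_\Lambda(t)$ at each time $t$.

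An *atom* is a function $e^{i(\xi x-\tau t)}a(t,x)$ attached to a point $(t_*,x_*)$, where $\mu^{-M}\le t_*\lesssim1$ and $L\le|x_*|\le\mu^M$. With $W=W_\Lambda(t_*,x_*)$, we require:

1. $a$ is supported in $|t-t_*|\le1/W$, $|x-x_*|\le1$, and $|\partial_t^i\partial_x^ja|\lesssim_{i,j}\mu^MR^{C(i+j)}W^i$;
2. $(\xi,\tau)=\sum_j\sigma_j(v_j^2,v_j^3)$, where $v_j$ is $\Lambda_j$-admissible at $(t_*,x_*)$ and the $\Lambda_j$ are disjoint nonempty sublists of $\Lambda$.

The class $\mathscr C(\Lambda)$ consists of all sums of a negligible function, an interior function, and at most $\mu^M$ atoms with uniform constants.

Atoms are supported in $t>0$, because $1/W\le t_*/L$. An atom with $|x_*|\preceq L$ is an interior function. Every element of $\mathscr C(\Lambda)$ has frequency $\preceq\lambda_1$.

**Lemma 3.4.** *We have $\mathscr C(\Lambda')\cdot\mathscr C(\Lambda'')\subset\mathscr C(\Lambda'\sqcup\Lambda'')$. The class $\mathscr C(\Lambda)$ is stable under $\partial_x$, under $G$, and under multiplication by coefficients.*

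*Proof.* Suppose the center of an atom moves by $\preceq1/W$ in $t$ and by $\preceq1$ in $x$. This changes $W$ by a bounded factor, and it preserves admissibility because $|v_j|\preceq W$. So atoms can be subdivided and recentered.

In particular, atoms for $\Lambda'$ or $\Lambda''$ split into atoms at the finer time scale of $\Lambda'\sqcup\Lambda''$. The product of two overlapping atoms is then an atom, whose list of velocities is the union of the two lists. A product with an interior function is interior, since only atoms with $|x_*|\preceq L$ contribute.

On interior functions, the last assertion follows from Lemma 2.5(2). On atoms, coefficients act as constants and $G$ acts as $G_0$, by Lemma 2.5(3). The multiplier $G_0$ has a smooth symbol. It preserves the bounds on $a$ and spreads the support by $\preceq1$, up to a negligible term. ∎

### 3.3. Propagation

**Proposition 3.5.** *Let $f\in\mathscr C(\Lambda)$, and let $w(0)$ be concentrated in $|x|\le L$ with frequency $\preceq\lambda_1$. If $\partial_tw=\mathcal Aw+f$, then $w\in\mathscr C(\Lambda)$.*

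*Proof.* *Step 1: the flat equation.* We first prove the statement with $\mathcal A_0$ in place of $\mathcal A$.

Consider a source with the following form. It is supported in a time interval $\mathcal I\ni t_*$ of length $\preceq\langle\xi\rangle^{-1/2}$, it is concentrated in $|x-x_*|\preceq1$, and it equals $e^{i\xi x}$ times a function of frequency $\preceq1$. If $|\xi|$ exceeds a suitable power of $R$, split it into the two modes $e^{\mp it\omega(D)}$ and write $(\xi,\pm|\xi|^{3/2})=\sigma(v^2,v^3)$. Otherwise do not split it, and put $v=0$.

For large $|\xi|$ we have $\pm\omega(\xi+\xi')=\sigma v^3+\frac32v\xi'+O(\langle\xi'\rangle^2)$, and the higher derivatives of $\omega$ are bounded. For small $|\xi|$, the matrix $e^{t\mathcal A_0(\xi)}$ is smooth in $\xi$. In both cases the Duhamel integral is a *beam* $e^{i\sigma(v^2x-v^3t)}a$. Its amplitude has frequency $\preceq1$ and is concentrated at distance $\preceq1$ from the ray of velocity $\frac32v$ through $(t_*,x_*)$. After $\mathcal I$, each time derivative of $a$ costs a factor $\preceq\langle v\rangle$.

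If $v$ is admissible at $(t_*,x_*)$, it is admissible along this ray. Then the part of the beam in $|x|\preceq L$ is interior. The part outside this region and after $\mathcal I$ is a sum of atoms with the single velocity $v$.

An interior $f$ splits, up to a negligible term, into polynomially many such sources, with $|x_*|\preceq L$ and $\langle\xi\rangle\preceq K(t_*)$. Their velocities are admissible, because $|x_*-\frac32t_*v|\preceq L+t_*k^{1/2}\preceq Y(k)$. During $\mathcal I$ their beams stay in $|x|\preceq L$. So these beams lie in $\mathscr C(\Lambda)$. The initial datum is treated in the same way, with $t_*=0$.

Now let $f$ be an atom. It is a source of the above form, because $\langle\xi\rangle^{1/2}\preceq W$. For each mode there are two cases, separated by a large constant $C'$.

* If $|\tau-\sigma v^3|\ge R^{C'}W$, we integrate by parts repeatedly in time. Each step gains a factor $R^{-1}$. Up to a negligible term, the Duhamel integral is a sum of atoms with the same $(\xi,\tau)$.
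* If $|\tau-\sigma v^3|\le R^{C'}W$, then $v$ is admissible by Lemma 3.2. During $\mathcal I$, time derivatives of the amplitude of the beam cost $\preceq W$. So the whole beam lies in $\mathscr C(\Lambda)$.

*Step 2: the background.* Write $w=w^0+w^1$, where $w^0\in\mathscr C(\Lambda)$ is the flat solution. Then
$$\partial_tw^1=\mathcal Aw^1+f^1,\qquad w^1(0)=0,\qquad f^1=(\mathcal A-\mathcal A_0)w^0.$$
By Lemma 2.5, $w^1$ is moderate, and $f^1$ is interior and concentrated in $|x|\le2\ell$. Let $\chi\in C_c^\infty(-5,5)$ equal $1$ on $[-3,3]$. We claim that $\chi(y/\ell)w^1$ is interior.

Fix $t_1$ and let $R^{C'}K(t_1)\le k\le\mu^M$, with $C'$ large. Higher frequencies are negligible because $w^1$ is moderate. By Lemma 2.6, the Fourier transform in $y$ of either component of $\chi(y/\ell)w^1(t_1)$ at frequency $-k$ is $\Omega(w^1,z_++z_-)(t_1)$, up to a factor polynomial in $\mu$ and a negligible error. By (2.2), this pairing equals
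$$\int_0^{t_1}\Omega(f^1,z_++z_-)\,dt.$$

For $r\le-100\ell$ the two factors are concentrated in disjoint sets. For $-100\ell\le r\le0$ we have $K(t)\le4K(t_1)$. Indeed, either $K(t_1)=\lambda_1$, or $t_1k^{1/2}\ge L$ and then $t\ge t_1/2$. So $f^1(t)$ has frequency $\le k/R$, and integration by parts in $y$ shows that the integrand is negligible. Complex conjugation handles the frequency $+k$. This proves the claim.

It follows from Lemma 2.5 that $(\mathcal A-\mathcal A_0)w^1$ is interior. Thus $w^1$ solves the flat equation with an interior source, and Step 1 applies. ∎

## 4. The five-wave interaction

In this section we show that the interaction of §1.3.4 has a nonzero coefficient. All frequencies that occur will be $\gtrsim\mu$. We may therefore replace $\tanh(b|\xi|)$ by $1$, with exponentially small errors, and take $\omega(k)=(k^3+gk)^{1/2}$.

### 4.1. The amplitude

Let $(\sigma_1,\dots,\sigma_4)=(+,+,-,-)$ and $(\xi_j,\tau_j)=\sigma_j(k_j,\omega(k_j))$. Put $E_{\{j\}}=(1,-i\tau_j/|\xi_j|)$. For $S\subset\{1,2,3,4\}$, let $\xi_S$ and $\tau_S$ be the partial sums.

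For $|S|\ge2$, define $N_S$ by
$$e^{i\xi_Sx}N_S=\sum d^mF(0)\big[e^{i\xi_{S_1}x}E_{S_1},\dots,e^{i\xi_{S_m}x}E_{S_m}\big],$$
where the sum runs over partitions of $S$ into $m\ge2$ blocks. For $|S|=2,3$, define
$$E_S=(-i\tau_S-\mathcal A_0(\xi_S))^{-1}N_S=\frac1{P_S}\begin{pmatrix}-i\tau_S&|\xi_S|\\-g-\xi_S^2&-i\tau_S\end{pmatrix}N_S,\qquad P_S=\omega(|\xi_S|)^2-\tau_S^2.$$
Finally, put $\mathcal M_S=-i\tau_SN_S^1+|\xi_S|N_S^2$ and $\mathcal M=\mathcal M_{1234}$.

We call a configuration *resonant* if $(\xi_{1234},\tau_{1234})=(k_5,-\omega(k_5))$ with $k_5>0$. We take
$$k_1,k_2=\lambda(1\pm ph),\qquad k_3,k_4=\lambda(1\mp qh-h^2/2),\qquad k_5=\lambda h^2,\qquad\gamma=g/k_5^2,\tag{4.1}$$
with $1<p<2$ and $h,\gamma$ small.

By Taylor expansion, the resonance condition reads $q^2=p^2+2+O(h)$. It defines an analytic function $q(p,h,\gamma)>0$. The signs of all the $\xi_S$ are fixed; in particular $\xi_{13}>0>\xi_{24}$. To leading order,

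* $P_S=4\lambda^3$ for $S=\{1,2\}$ and $S=\{3,4\}$;
* $P_S=-\frac94(q\pm p)^2\lambda^3h^2$ for the other pairs;
* $P_S=\pm3\lambda^3h^2$ for the triples.

So $|P_S|\gtrsim\lambda^2k_5$. By homogeneity, $\mathcal M=\lambda^6\Psi(p,h,\gamma)$, where $h^4\Psi$ is analytic near $h=\gamma=0$.

### 4.2. Non-vanishing

**Lemma 4.1.** *The function $\Psi(p,h,0)$ is not identically zero.*

*Proof.* Let $g=0$, $v_j=k_j^{1/2}$ for $j\le4$, and $v_5=-k_5^{1/2}$. The configurations (4.1) form an open set of smooth real points of the cone
$$\mathcal V=\{v\in\mathbb C^5:\ v_1^n+v_2^n=v_3^n+v_4^n+v_5^n\ \text{ for }n=2,3\}.$$
This complete intersection has dimension three. It is singular only where all the nonzero $v_j$ are equal, that is, on finitely many lines. By Serre's criterion it is normal, and since it is connected, it is irreducible.

Replace each $|\xi_S|$ by $\pm\xi_S$, with its fixed sign. Then $Q=\mathcal M\prod_{|S|=2,3}P_S$ is a polynomial in $v$. If $\Psi(\cdot,\cdot,0)$ vanished, $Q$ would vanish on all of $\mathcal V$. So it suffices to find one complex point of $\mathcal V$ where $Q\ne0$.

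On $\mathcal V$, the ten factors $P_S$ correspond to the ten pairs in $\{1,\dots,5\}$, a triple being matched with its complement. Consider a pair of velocities $(v,v')$. If both indices lie in $\{1,2\}$ or both lie in $\{3,4,5\}$, the factor is
$$(v^2+v'^2)^3-(v^3+v'^3)^2=v^2v'^2(3v^2-2vv'+3v'^2).$$
Otherwise, for a suitable ordering of the pair, it is
$$(v^2-v'^2)^3-(v^3-v'^3)^2=-v'^2(v-v')^2(3v^2+4vv'+2v'^2).$$

Write $\alpha=-1+i/\sqrt2=\rho u$, with $\rho=\sqrt{3/2}$ and $|u|=1$. Then $\alpha^n+\bar\alpha^n=1$ for $n=2,3$. Also $u$ is not a root of unity, since $\operatorname{Re}u^2=1/3$. For nonzero velocities, the first expression vanishes only when $v'/v=u^{\pm2}$. The second vanishes only when $v'/v\in\{1,\rho u^{\pm1}\}$.

Take
$$(v_1,\dots,v_5)=(\rho^{-1}u,\ \rho u^{-3},\ u^2,\ u^{-2},\ \rho u).$$
For $n=2,3$ we have $v_1^n-v_3^n=1$, $v_4^n-v_2^n=\bar\alpha^n$ and $v_5^n=\alpha^n$. So this point lies on $\mathcal V$, and $P_{13}=P_{24}=0$ there.

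The other eight factors are nonzero. For the first kind, the ratios are $\rho^2u^{-4}$, $u^4$, $\rho u^{-1}$ and $\rho u^3$. For the second kind, they are $\rho u^{-3}$, $\rho^2$, $\rho u^{-5}$ and $u^{-4}$. Hence only those terms of $\mathcal M$ that contain both denominators $P_{13}$ and $P_{24}$ contribute to $Q$. There is exactly one, namely $d^2F(0)[E_{13},E_{24}]$.

Where $P_S=0$, the vector $P_SE_S$ equals $\mathcal M_S\cdot(1,-i\tau_S/|\xi_S|)$. So, up to a nonzero factor, $Q$ is a product of three quadratic amplitudes. In each of them the two inputs $a,b$ have frequencies of opposite signs. Label them so that $\xi=\xi_a+\xi_b$ has the sign of $\xi_a$.

The quadratic part of $F$ is
$$\big(-\partial_x(\eta\psi_x)-|D|(\eta|D|\psi),\ \tfrac12(|D|\psi)^2-\tfrac12\psi_x^2\big).$$
For such inputs it gives $N=(2\xi\xi_bE_a^1E_b^2,\,0)$. So each of the three amplitudes is a monomial in nonzero quantities, and $Q\ne0$. ∎

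**Proposition 4.2.** *There is an absolute constant $C$ with the following property. For every $A_0$, there are $A>A_0$, $p\in(1,2)$, $c_*\ne0$ and $m\le C$ such that $\mathcal M=(c_*+o(1))\mu^{-m}$ as $\mu\to\infty$. This holds on all resonant configurations (4.1) whose parameters satisfy $k_5/\mu\to1$, $\lambda/\mu^2\to A^2$ and $p'\to p$.*

*Proof.* Put $\lambda=A^2k_5^2$ and $e=k_5^{-1/2}$. Then $h=e/A$ and $\gamma=ge^4$, so
$$\Psi=\sum c_{ij}(p)\,h^i\gamma^j=\sum c_{ij}(p)\,g^jA^{-i}e^{i+4j}.$$
By Lemma 4.1, some $c_{i_00}$ is not identically zero, and $i_0$ is absolute. Terms with the same power of $e$ have different powers of $A$, so they cannot cancel identically. The first nonzero coefficient in $e$ thus has order at most $i_0$. It is analytic in $(p,A)$, and we choose a point with $A>A_0$ where it does not vanish. ∎

## 5. Smoothing and echoes for water waves

### 5.1. Taylor expansion about a background

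Let $f_1,\dots,f_n$ be data concentrated in $|x|\le L$. Suppose each carries a label in $[L^2,\mu^9]$ that bounds its frequency. For $S\subset\{1,\dots,n\}$, define $w_S$ by
$$\partial_tw_S=\mathcal Aw_S+\sum d^mF(U_*)[w_{S_1},\dots,w_{S_m}],\tag{5.1}$$
where the sum runs over partitions of $S$ into $m\ge2$ blocks. The initial values are $w_{\{j\}}(0)=f_j$, and $w_S(0)=0$ for $|S|\ge2$. The map $\mathcal T_n(f_1,\dots,f_n)=w_{\{1,\dots,n\}}$ is symmetric and multilinear.

By Lemma 3.4 and Proposition 3.5, $w_S\in\mathscr C(\Lambda_S)$, where $\Lambda_S$ lists the labels of the $f_j$ with $j\in S$. In particular $\|w_S\|_{X^6}\lesssim\mu^{60}\|w_S\|_{X^{1/2}}+O(\mu^{-\infty})$. With (2.3) and (D1), induction gives
$$\|w_S\|_{L^\infty X^6}\lesssim\mu^{60(2|S|-1)}\prod_{j\in S}\|f_j\|_{X^{1/2}}+O(\mu^{-\infty}).\tag{5.2}$$

Suppose that $f$ is real and that $\|\mathcal T_n(f,\dots,f)\|_{L^\infty X^6}\lesssim\kappa^n$ for $n\le n_0$, where $\kappa\to0$. By Taylor's formula and (2.5), any solution $U$ bounded in $X^6$ satisfies
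$$\Big\|U-U_*-\sum_{n\le n_0}\frac{\mathcal T_n(f,\dots,f)}{n!}\Big\|_{L^\infty X^{1/2}}\lesssim\|U(0)-U_*(0)-f\|_{X^{1/2}}+\kappa^{n_0+1}.\tag{5.3}$$

### 5.2. Proof of Theorem 1.2

Let $\Pi_\lambda$ denote the Littlewood–Paley projections. Take $\nu=\mu^{127/s}$, and let $U_*$ be the solution with data $\Pi_{\le\nu}U(0)$. By Lemma 2.4 it is a background with $\ell=\nu^5$. Thus $L=\mu^{C_2/s}$ with $C_2$ absolute, and $L\le\mu^{1/100}$ if $s_0$ is large.

Let $f=\sum\Pi_\lambda U(0)$, where the sum runs over dyadic $\nu<\lambda\le\mu^9$. Each piece is concentrated in $|x|\le L$, and we give it the label $\max(\lambda,L^2)$. In (5.2), such a piece contributes a factor
$$\lesssim\mu^{125}\lambda^{-s}\lesssim\mu^{-2}.$$
So (5.3) applies with $\kappa=\mu^{-1}$ and $n_0\ge8s$, and its right side is $O(\mu^{-8s})$.

Fix $t_0>0$ and $\chi\in C_c^\infty(\mathbb R)$. We estimate $\Pi_\mu(\chi U(t_0))$. The background contributes a negligible amount. Expanding the $\mathcal T_n$ gives $O((\log\mu)^{n_0})$ terms $w\in\mathscr C(\Lambda)$.

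Atoms vanish on the support of $\chi$. So $\Pi_\mu(\chi w(t_0))$ is negligible unless $\mu\preceq K_\Lambda(t_0)$. In that case
$$t_0^2\mu\le L^4\Big(1+\frac{\lambda_4}\mu+\frac{\lambda_4\lambda_6}{\mu^2}\Big).$$
For large $\mu$ there are then two possibilities.

* If $\lambda_4\ge\mu^2L^{-5}$, four pieces have at least this frequency. By (5.2), $\|w\|_{X^6}\lesssim\mu^{500}(\mu^2L^{-5})^{-4s}=\mu^{-8s+500+20C_2}$.
* Otherwise $\lambda_4\lambda_6\ge\mu^3L^{-5}$ and $\lambda_6>L^2$. The six largest labels are then true frequencies, and their product is at least $(\lambda_4\lambda_6)^3$. So $\|w\|_{X^6}\lesssim\mu^{-9s+750+15C_2}$.

Hence $\|\Pi_\mu(\chi U(t_0))\|_{L^2}\lesssim\mu^{-8s+C}$ for all large $\mu$, with $C$ absolute. The theorem follows. ∎

### 5.3. Proof of Theorem 1.3

#### 5.3.1. Reduction

By Lemma 2.4, $\mathcal O$ is open. Put $N=8s+C_0$. By (2.5), the sets $\{\|\eta(t_0)\|_{H^N(J)}\le n\}$ are closed in $\mathcal O$. We must show that they have empty interior.

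Suppose that one of them contains a ball. We may center this ball at data $U_*(0)\in C_c^\infty(I)^2$. By Lemma 2.4, the fixed solution $U_*$ is a background on $[0,t_0]$ for every $\epsilon>0$. We choose $\epsilon$ so that $L=\mu^{1/100}$.

#### 5.3.2. Five wave packets

Choose $A$ large and $p$ as in Proposition 4.2. Let $k_1^0,\dots,k_5^0$ be the resonant configuration with $k_5^0=\mu$ and $\lambda=A^2\mu^2$. Pick $x_I\in I$ and $x_J\in J$. Let $(t_c,x_c)$ be the intersection of the two lines
$$x=y(0,x_I)+t\,\omega'(\lambda),\qquad x=y(t_0,x_J)+(t_0-t)\,\omega'(\mu).$$
Then $t_c\sim t_0A^{-1}\mu^{-1/2}$ and $x_c\sim\frac32t_0\mu^{1/2}$.

Put $(\xi_5,\tau_5)=(-k_5,\omega(k_5))$ and $E_{\{5\}}=(1,-i\tau_5/k_5)$. Fix $0\le\beta\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and set
$$e_j=\beta\Big(\frac{k_j-k_j^0}\ell\Big)e^{i\xi_j(x-x_c)-i\tau_j(t-t_c)},\qquad w_S^0=\int E_S\prod_{j\in S}e_j\,dk_j .$$
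Here $S=\{5\}$, or $S\subset\{1,2,3,4\}$ with $1\le|S|\le3$. Define $n^0$ in the same way, with $N_{1234}$ in place of $E_S$. By construction, the $w_S^0$ solve (5.1) about the rest state, and $n^0$ is the quartic source.

On the supports, the denominators $P_S\gtrsim\lambda^2\mu$ vary by only $O(\lambda^2\ell)$. So we can apply non-stationary phase in each $k_j$. It shows that $w_S^0$ is concentrated at distance $\le\ell^{-1/2}$ from *each* of the rays $j\in S$. These rays pass through $(t_c,x_c)$, with velocities $\omega'(k_j^0)$ for $j\le4$ and $-\omega'(\mu)$ for $j=5$.

At $t=0$ the four fast rays are at the points
$$y(0,x_I)-\frac{3t_0}{4A}p_j+o(1),\qquad(p_1,\dots,p_4)=(p,-p,-q,q).$$
These points are distinct. For $A$ large they lie inside $y(0,I)$. It follows that $n^0$ and the $w_S^0$ with $|S|\ge2$ are negligible for $|t-t_c|\ge t_c/2$, and decay rapidly in $t$.

For each $j$, apply Lemma 2.6 at the time when ray $j$ passes through $x=3\ell$, taking complex conjugates when $\xi_j<0$. We obtain solutions $z_j$ of $\partial_tz=\mathcal Az$ with the following properties.

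* They satisfy $z_j\equiv w^0_{\{j\}}$ as long as ray $j$ lies in $x\ge3\ell$.
* For the remaining times, $z_j$ is concentrated within $o(1)$ of the same ray, read in the coordinate $y$.

So for $j\le4$, $z_j(0)\equiv f_j$ for some $f_j\in C_c^\infty(I)^2$ of frequency $\lesssim\lambda$, with $\|f_j\|_{X^\sigma}\lesssim\lambda^{\sigma+1}$. Likewise, $z_5(t_0)$ is concentrated near $x_J$.

Apply Lemma 2.6 once more, at $t_1=t_0$. It gives a packet $z_5'$ that moves to the right and whose first component at $t_0$ is opposite to that of $z_5$. It is concentrated in $x\le6\ell$ for all $t\le t_0$. The sum $z=z_5+z_5'$ satisfies
$$z(t_0)\equiv(0,\Gamma),\qquad\Gamma\in C_c^\infty(J),\qquad\|\Gamma\|_{L^2}\lesssim\mu,\qquad\|\Gamma\|_{H^{-N}}\lesssim\mu^{1-N}.\tag{5.4}$$

#### 5.3.3. The quartic term

We claim that the solutions of (5.1) with data $f_1,\dots,f_4$ satisfy $w_{\{j\}}\equiv z_j$ and $w_S\equiv w_S^0$ for $|S|=2,3$. We also claim that the source for $S=\{1,2,3,4\}$ is $\equiv n^0$.

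For $t\le t_c/2$, the four packets are concentrated in disjoint sets. By Lemma 2.5(4), $G$ acts locally on each of them, also after multiplication by coefficients. So every elementary expression that involves two of them is negligible.

For $t\ge t_c/2$, all four packets lie in $x\gtrsim\mu^{1/2}$, where $d^mF(U_*)$ may be replaced by $d^mF(0)$. The claim now follows from Lemma 2.5(1), by induction on $|S|$.

Let $\zeta_4$ be the first component of $\mathcal T_4(f_1,\dots,f_4)(t_0)$. On the set where $n^0$ is concentrated, $z\equiv w^0_{\{5\}}$. So (2.2) gives, up to $O(\mu^{-\infty})$,
$$\int\zeta_4\Gamma\,dx=\int_{\mathbb R}\Omega(n^0,w^0_{\{5\}})\,dt=-(2\pi)^2\int\frac{\mathcal M}{k_5}\,\delta\Big(\sum_{j=1}^5\xi_j\Big)\,\delta\Big(\sum_{j=1}^5\tau_j\Big)\prod_{j=1}^5\beta\Big(\frac{k_j-k_j^0}\ell\Big)dk_j .$$

Eliminate $k_5$. The derivatives of $\sum\tau_j$ in $k_1,\dots,k_4$ all have size $\simeq\lambda^{1/2}$. So the positive measure in the last integral has mass $\gtrsim\lambda^{-1/2}$. By Proposition 4.2, $\mathcal M$ has an almost constant argument on its support. Therefore
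$$\Big|\int\zeta_4\Gamma\,dx\Big|\gtrsim\mu^{-C_3},\tag{5.5}$$
with $C_3$ absolute.

#### 5.3.4. Conclusion

Let $\varepsilon=\lambda^{-s-2}\simeq\mu^{-2s-4}$. For $\theta\in\mathbb T^4$, let $(\eta^\theta,\psi^\theta)$ be the solution with data
$$U_*(0)+\varepsilon\sum_{j=1}^4\big(e^{i\theta_j}f_j+e^{-i\theta_j}\bar f_j\big).$$
These data converge to $U_*(0)$ in $X^s_I$. So they lie in our ball for large $\mu$, and (5.4) gives $|\int\eta^\theta(t_0)\Gamma\,dx|\lesssim\mu^{1-N}$.

By (5.2), we may apply (5.3) with $n_0=4$ and $\kappa=\varepsilon\mu^{123}$. Multiply the expansion by $e^{-i(\theta_1+\dots+\theta_4)}$ and average over $\theta$. The only surviving term is $\varepsilon^4\mathcal T_4(f_1,\dots,f_4)$. With (5.5), we obtain
$$\varepsilon^4\mu^{-C_3}\lesssim\mu^{1-N}+\varepsilon^5\mu^{616}.$$
If $s_0$ is large, the last term is absorbed by the left side. Letting $\mu\to\infty$ gives $N\le8s+17+C_3$. This is false once $C_0>17+C_3$. ∎

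## List of notations

* $X^s$, $X^s_I$: phase space, and its subspace of data supported in $\bar I$
* $\ell$, $L$, $R$: size of the background, size of the interior region, and an arbitrarily small power of $\mu$
* $\equiv$, $\preceq$: equality up to negligible terms, and inequality up to powers of $R$
* $Y_\Lambda$, $K_\Lambda$, $W_\Lambda$: admissible offset, interior frequency, and local time frequency scale
* $\mathscr C(\Lambda)$: sums of interior functions and atoms
* $\mathcal T_n$, $\mathcal M$: Taylor coefficients of the flow, and the five-wave amplitude

## References

1. T. Alazard, N. Burq, C. Zuily, *On the water-wave equations with surface tension*, Duke Math. J. 158 (2011).
2. T. Alazard, G. Métivier, *Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves*, Comm. PDE 34 (2009).
3. N. Arkani-Hamed, F. Calisto, N. Ussembayev, W. W. Zhao, Z. Zhou, *Surface water wave scattering and the hydrotope*, arXiv:2606.28280.
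4. M. Beals, *Self-spreading and strength of singularities for solutions to semilinear wave equations*, Ann. of Math. 118 (1983).
5. J. Bona, R. Smith, *The initial-value problem for the Korteweg–de Vries equation*, Philos. Trans. Roy. Soc. London A 278 (1975).
6. J.-M. Bony, *Calcul symbolique et propagation des singularités pour les équations aux dérivées partielles non linéaires*, Ann. Sci. ENS 14 (1981).
7. J. Bourgain, *Periodic Korteweg de Vries equation with measures as initial data*, Selecta Math. 3 (1997).
8. H. Christianson, V. M. Hur, G. Staffilani, *Local smoothing effects for the water-wave problem with surface tension*, arXiv:0809.4515.
9. W. Craig, T. Kappeler, W. Strauss, *Gain of regularity for equations of KdV type*, Ann. IHP Anal. Non Linéaire 9 (1992).
10. W. Craig, T. Kappeler, W. Strauss, *Microlocal dispersive smoothing for the Schrödinger equation*, Comm. Pure Appl. Math. 48 (1995).
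11. V. M. Hur, *Gain of regularity for water waves with surface tension*, arXiv:1210.0162.
12. T. Kato, *On the Cauchy problem for the (generalized) Korteweg–de Vries equation*, Adv. Math. Suppl. Stud. 8 (1983).
13. D. Lannes, *The water waves problem*, Math. Surveys Monogr. 188, AMS, 2013.
14. S. Nakamura, *Propagation of the homogeneous wave front set for Schrödinger equations*, Duke Math. J. 126 (2005).
15. J. Szeftel, *Microlocal dispersive smoothing for the nonlinear Schrödinger equation*, SIAM J. Math. Anal. 37 (2005).
16. J. Wunsch, *Propagation of singularities and growth for Schrödinger operators*, Duke Math. J. 98 (1999).
17. H. Zhu, *Propagation of singularities for gravity-capillary water waves*, arXiv preprint (2018); Anal. PDE 17 (2024).
18. N. Hayashi, K. Nakamitsu, M. Tsutsumi, *On solutions of the initial value problem for the nonlinear Schrödinger equations in one space dimension*, Math. Z. 192 (1986).
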